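\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{conj}[theorem]{Conjecture}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\RUC}{RUC}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\cl}{cl}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

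\title{Affine sorts and the Ellis problem for topological groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ellis asked whether the greatest ambit of a topological group is canonically isomorphic to the Ellis semigroup of its universal minimal flow. Pestov conjectured that this happens only for precompact groups. We disprove the conjecture by adding affine sorts. The counterexamples include the automorphism groups of regular trees of finite degree at least three, an oligomorphic group, and a two-dimensional Lie group. We then prove that a noncompact locally compact group is a counterexample exactly when it fails the separated covering property, and that this cannot happen if conjugation has zero entropy. As a consequence, the conjecture holds for connected locally compact groups, and we obtain a complete answer to the Ellis problem for Lie groups.
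\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
We study how much of the dynamics of a topological group $G$ can be recovered from its minimal flows. The greatest ambit $S(G)$ is a semigroup which acts on every $G$-flow, in particular on the universal minimal flow $M(G)$. This gives a continuous epimorphism
$$\Theta\colon S(G)\longrightarrow \E(M(G))$$
onto the Ellis semigroup of $M(G)$. The \emph{Ellis problem} (see \cite{El,dV,Pe}) asks whether $\Theta$ is an isomorphism. If it is, we say that $G$ has \emph{property} (E). Precompact groups have (E), because for them both semigroups are the compact completion of $G$.

For $G=\Z$, the problem goes back to Furstenberg \cite{Fu}, and Glasner and Weiss \cite{GW} showed that (E) fails. Pestov \cite{Pe} showed that it fails for many large groups, and proposed the following general answer.

\begin{conj}[Pestov]\label{conj:pestov}
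A topological group has (E) if and only if it is precompact.
\end{conj}

Barto\v{s}ov\'a and Zucker \cite{BZ} confirmed the conjecture for several automorphism groups of countable structures. The strongest general result known to us is due to Glasner, Tsankov, Weiss and Zucker.

\begin{fact}[\cite{GTWZ}]\label{fact:GTWZ}
No infinite discrete group has \textup{(E)}.
\end{fact}

To our knowledge, the conjecture has remained open even for Lie groups.

\subsection{Counterexamples}
A related construction appears in the work of Gannon, Hoffmann and Krupi\'nski \cite{GHK}. They identify Ellis semigroups of automorphism groups with convolution semigroups of types. They then encode the dynamics of a definable group in automorphism dynamics by \emph{adding an affine sort}, that is, a principal homogeneous space for the group. This construction is due to Hrushovski; see also \cite{GN}.

We use a similar construction, under the same name, for a compact group $K$ on which a group $\Gamma$ acts by automorphisms. The flow $K$ is far from minimal, since the identity is fixed. Its affine copy $A$, however, is a minimal flow of $K\rtimes\Gamma$, and $K$ is recovered from $A\times A$ by taking differences. So the Ellis semigroup of a minimal flow can remember that of a full shift. This mechanism shows that Conjecture \ref{conj:pestov} is false. The following groups have (E):
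\begin{enumerate}
\item an extension $K\rtimes\Gamma$, with $K$ profinite, of any given non-archimedean group $\Gamma$, for instance $(\Z/2\Z)^{\Z}\rtimes\Z$ (Theorem \ref{thm:extension});
\item the automorphism group of the $d$-regular tree, for $3\le d<\infty$ (Theorem \ref{thm:tree});
\item an oligomorphic group with metrizable universal minimal flow and no nontrivial compact normal subgroup (Theorem \ref{thm:oligo});
\item the Lie group $\mathbb{T}^2\rtimes_B\Z$, for any hyperbolic $B\in\GL_2(\Z)$ (Example \ref{ex:torus}).
\end{enumerate}

\subsection{Classification of locally compact groups}
In the second part of the paper, we determine what should replace the conjecture in the locally compact case. The \emph{separated covering property} was introduced in \cite{GTWZ}, where it was proved for infinite discrete groups. We extend the definition to locally compact groups (Definition \ref{def:scp}) and prove the following.
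\begin{enumerate}
\item A noncompact locally compact group has (E) if and only if it fails the separated covering property (Theorem \ref{thm:dichotomy}).
\item Groups whose conjugation action has zero entropy have the separated covering property (Theorem \ref{thm:entropy}). Hence (E) fails for every locally compact group with noncompact identity component (Corollary \ref{cor:connected}).
\item A noncompact Lie group $G$ has (E) if and only if $G^0$ is compact, $G/G^0$ is virtually infinite cyclic, and some $\Ad(g)$ has an eigenvalue off the unit circle (Theorem \ref{thm:lie}).
\end{enumerate}
Our Lie groups may have any number of components, so (3) contains Fact \ref{fact:GTWZ}.

Two arguments in this part have clear predecessors. The induction in Lemma \ref{lem:induction} is a nonlinear form of Furstenberg's argument with restricted sets \cite{Fu}, which is also used in \cite{GTWZ}. The proof of Theorem \ref{thm:entropy} follows Bernshteyn's use of the local lemma for discrete groups \cite{Be}. The new point there is that the entropy of conjugation controls the dependency degree.

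\subsection{Structure of text}
Section \ref{sec:prelim} fixes notation and lists the results that we quote. Section \ref{sec:affine} constructs the totally disconnected counterexamples. Section \ref{sec:scp} proves the criterion for locally compact groups. Section \ref{sec:lie} treats entropy and Lie groups, and ends with two questions that we do not settle.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flows and Ellis semigroups}
Topological groups and compact spaces are Hausdorff. A \emph{$G$-flow} is a nonempty compact space with a jointly continuous action of $G$. Its \emph{Ellis semigroup} $\E(X)$ is the closure in $X^X$ of the set of maps $x\mapsto gx$. We refer to \cite{dV} for the material in this subsection.

Let $\RUC(G)$ be the algebra of bounded $f\colon G\to\R$ such that $\sup_g|f(vg)-f(g)|\to0$ as $v\to1$. Its spectrum is the \emph{greatest ambit} $S(G)$, a flow containing $G$ as a dense orbit. We identify $\RUC(G)$ with $C(S(G))$. Two sets $A,B\subseteq G$ have disjoint closures in $S(G)$ if $VA\cap B=\emptyset$ for some identity neighborhood $V$.

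For a point $x$ of a flow $X$, the map $g\mapsto gx$ extends to a continuous $G$-map $p\mapsto px$ from $S(G)$ to $X$. Every continuous $G$-map $\pi$ satisfies $\pi(px)=p\pi(x)$. The map $\Theta$ sends $p$ to the function $x\mapsto px$ on $M(G)$. It is onto, so (E) says that it is injective.

\begin{definition}
For $p,q\in S(G)$, write $p\sim q$ if $\Theta(p)=\Theta(q)$. A flow $X$ is \emph{visible} if $p\sim q$ implies $px=qx$ for all $x\in X$. A function $f\in\RUC(G)$ is \emph{visible} if $p\sim q$ implies $f(p)=f(q)$.
\end{definition}

\begin{remark}
The following are immediate.
\begin{enumerate}
\item Minimal flows are visible, being factors of $M(G)$. Products and factors of visible flows are visible.
\item The visible functions form a closed subalgebra of $\RUC(G)$. It contains $g\mapsto\varphi(gx)$ whenever $X$ is visible, $x\in X$ and $\varphi\in C(X)$.
\item $G$ has (E) if and only if every function in $\RUC(G)$ is visible.
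\end{enumerate}
\end{remark}

For $U\le G$, we call a function $f$ on $G$ \emph{$U$-invariant} if $f(ug)=f(g)$ for all $u\in U$ and $g\in G$. A group is \emph{non-archimedean} if its open subgroups form a neighborhood basis at $1$.

\begin{fact}[Veech \cite{Ve}]\label{fact:veech}
A locally compact group $G$ acts freely on $M(G)$.
\end{fact}

\subsection{Separated sets}
For $D\subseteq G$, a set $S\subseteq G$ is \emph{$D$-separated} if $st^{-1}\notin D$ for all distinct $s,t\in S$. The notion does not change if $D$ is replaced by $D\cup D^{-1}\cup\{1\}$. If $V$ is a symmetric identity neighborhood and $\Lambda$ is a maximal $V$-separated set, then $G=V\Lambda$.

\begin{lemma}\label{lem:sep}
Let $V$ be an identity neighborhood and let $D\subseteq G$ be compact, with $1\in D$.
\begin{enumerate}
\item There is $b<\infty$ such that $|\Lambda\cap Dg|\le b$ for every $V$-separated $\Lambda$ and every $g\in G$.
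\item There is $b'<\infty$ such that every $V$-separated set is a union of $b'$ sets which are $D$-separated.
\item Let $E\subseteq G$ be finite and let $S$ be $E^{-1}DE$-separated. For each $s\in S$, let $E_s\subseteq E$ be $D$-separated. Then the sets $E_ss$ are pairwise disjoint, and their union is $D$-separated.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose an identity neighborhood $V_1$ with $V_1V_1^{-1}\subseteq V$, and cover $D$ by sets $V_1d_1,\dots,V_1d_b$. Each $V_1d_ig$ contains at most one point of $\Lambda$.

(2) Join distinct points $s,t$ if $st^{-1}\in D\cup D^{-1}$. By (1), this graph has bounded degree. Color it greedily.

(3) Suppose that $es(e's')^{-1}\in D$, where $e\in E_s$ and $e'\in E_{s'}$. Then $ss'^{-1}\in E^{-1}DE$, so $s=s'$. Hence $ee'^{-1}\in D$, and $e=e'$.
\end{proof}

\subsection{Facts from combinatorics and group theory}
The next fact is the Lov\'asz local lemma \cite[Corollary 5.1.2]{AS}, extended to infinite families by compactness.

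\begin{fact}\label{fact:LLL}
Consider independent fair random bits and a family of events, each determined by a specified finite set of bits. Suppose that each event has probability at most $p$ and shares a bit with at most $\Delta$ events, itself included. If $ep\Delta\le1$, then some assignment of the bits avoids all the events.
\end{fact}

\begin{fact}\label{fact:groups}
\begin{enumerate}
\item (Gleason--Yamabe; see \cite{MZ}.) If $G$ is locally compact and $V$ is an identity neighborhood, then there are an open subgroup $G_1$ and a compact normal subgroup $N\subseteq V$ of $G_1$ such that $G_1/N$ is a Lie group.
\item (Cartan--Mal'cev--Iwasawa and Weil; see \cite{Ho}.) A noncompact connected Lie group has a one-parameter subgroup whose image is not relatively compact. Every such one-parameter subgroup is a proper map from $\R$.
\item (Justin \cite{Ju}.) A finitely generated group of at most linear growth is virtually cyclic.
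\item (Minkowski and Mal'cev; see \cite{Se}.) The group $\GL_d(\Z)$ is virtually torsion-free, and its abelian subgroups are finitely generated.
\end{enumerate}
\end{fact}

\section{Adding an affine sort}\label{sec:affine}
Each example in this section comes with a minimal flow $X$ and a ``difference map'' from $X\times X$ onto a full shift. We first record why this is enough.

\subsection{Injectivity criteria}

\begin{lemma}\label{lem:shift}
Let $G$ act on a discrete set $I$ with open stabilizers, and suppose that the flow $\{0,1\}^I$ is visible. Then, for each $i\in I$, all bounded $G_i$-invariant functions on $G$ are visible.
\end{lemma}

\begin{proof}
A $\{0,1\}$-valued $G_i$-invariant function has the form $g\mapsto z(g^{-1}i)=(gz)(i)$ for some $z\in\{0,1\}^I$, so it is visible. Every bounded $G_i$-invariant function is a uniform limit of linear combinations of these.
\end{proof}

We will combine this with the following observation. If $U\le G$ and $|f(ug)-f(g)|\le\epsilon$ for all $u\in U$ and $g\in G$, then $f$ is within $\epsilon$ of the $U$-invariant function $g\mapsto\sup_{u\in U}f(ug)$.

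\begin{lemma}\label{lem:compact}
Let $K\le G$ be compact. Suppose that $K$ acts freely on some minimal $G$-flow $X$ and that every $K$-invariant function in $\RUC(G)$ is visible. Then $G$ has \textup{(E)}.
\end{lemma}

\begin{proof}
Let $p\sim q$. Suppose that $q\notin Kp$. Choose $\varphi\in C(S(G))$ equal to $0$ on $Kp$ and to $1$ on $Kq$. Then $r\mapsto\max_{k\in K}\varphi(kr)$ is continuous and $K$-invariant, and it separates $p$ from $q$. This contradicts the hypothesis. So $q=kp$ for some $k\in K$. For any $x\in X$ we get $px=qx=k(px)$, and hence $k=1$.
\end{proof}

\subsection{Affine sort construction}
Let a topological group $\Gamma$ act continuously by automorphisms on a compact group $K$, and put $G=K\rtimes\Gamma$. We regard $K$ as a $G$-flow through the quotient $\Gamma$. The \emph{affine sort} $A$ is a second copy of the space $K$, with the action
$$(k,\gamma)\cdot a=k\,\gamma(a).$$

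\begin{proposition}\label{prop:affine}
The flow $A$ is minimal, $K$ acts freely on it, and the $G$-flow $K$ is visible.
\end{proposition}

\begin{proof}
The subgroup $K$ acts simply transitively on $A$. Define a continuous surjection $\delta\colon A\times A\to K$ by $\delta(a,b)=a^{-1}b$. For $g=(k,\gamma)$,
$$\delta(ga,gb)=\gamma(a)^{-1}k^{-1}k\,\gamma(b)=\gamma(\delta(a,b)).$$
So $K$ is a factor of $A\times A$.
\end{proof}

\begin{theorem}\label{thm:extension}
For every non-archimedean group $\Gamma$, there is a profinite abelian group $K$ with a continuous $\Gamma$-action such that $K\rtimes\Gamma$ has \textup{(E)}. If $\Gamma$ is Polish, then $K\rtimes\Gamma$ can be taken Polish.
\end{theorem}

\begin{proof}
Let $\mathcal U$ be a neighborhood basis at $1$ consisting of open subgroups, chosen countable if $\Gamma$ is Polish. Put $I=\bigsqcup_{U\in\mathcal U}\Gamma/U$, $K=(\Z/2\Z)^I$ and $G=K\rtimes\Gamma$. By Proposition \ref{prop:affine}, the full shift over $I$ is visible. The stabilizer in $G$ of the point $U\in I$ is $K\rtimes U$. So, by Lemma \ref{lem:shift}, bounded $(K\rtimes U)$-invariant functions are visible. By the observation after that lemma, every $K$-invariant function in $\RUC(G)$ is a uniform limit of such functions. Now apply Lemma \ref{lem:compact} with $X=A$.
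\end{proof}

\begin{cor}
Conjecture \ref{conj:pestov} is false. The noncompact, locally compact, metabelian group $(\Z/2\Z)^{\Z}\rtimes\Z$ has \textup{(E)}.
\end{cor}

\begin{proof}
Take $\Gamma=\Z$ and $\mathcal U=\{\{0\}\}$ in the previous proof.
\end{proof}

\subsection{Regular trees}
A compact normal subgroup is not needed. For trees, the role of the affine sort is played by the legal colorings familiar from \cite{BM}.

\begin{theorem}\label{thm:tree}
For $3\le d<\infty$, the automorphism group $G$ of the $d$-regular tree has \textup{(E)}.
\end{theorem}

\begin{proof}
Let $I$ be the vertex set. Fix $o\in I$, and put $K=G_o$, a compact open subgroup. Let $X$ be the flow of all colorings of the edges by $\{1,\dots,d\}$ which are bijective on the edges at each vertex. Working outwards from $o$, we see that for $x,y\in X$ there is exactly one $k\in K$ with $kx=y$. So $X$ is minimal, and $K$ acts freely on it.

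For $v\in I$, let $x_v$ be the restriction of $x$ to the edges at $v$. Define $\delta\colon X\times X\to\{\pm1\}^I$ by
$$\delta(x,y)(v)=\operatorname{sgn}(y_v\circ x_v^{-1}).$$
This map is continuous and equivariant. To see that it is onto, fix $x$ and choose $y$ outwards from $o$. When we reach a vertex $v$, at most one edge at $v$ has been colored. At least two edges remain, so we can obtain either sign at $v$. Thus $\{\pm1\}^I$ is visible, and Lemmas \ref{lem:shift} and \ref{lem:compact} apply.
\end{proof}

\subsection{An $\aleph_0$-categorical structure}
Write $A^{(n)}$ for the set of injective $n$-tuples from a set $A$. Consider the class of finite linearly ordered sets $A$ with arbitrary functions $f_n\colon A^{(n+1)}\to\Z/2\Z$, for $n\ge1$, viewed as relations. Let $(M,<,f)$ be its Fra\"iss\'e limit, where $f=(f_n)_{n\geq 1}$, and let $H=\Aut(M,<,f)$. The group $H$ is oligomorphic. The class is Ramsey by the Ne\v{s}et\v{r}il--R\"odl theorem \cite{NR}, since each instance involves only finitely many arities. So every $H$-flow has a fixed point \cite{KPT}.

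Let $K=\prod_{n\ge1}(\Z/2\Z)^{M^{(n)}}$. We view $K$ as the subgroup of $\prod_{n\ge1}(\Z/2\Z)^{M^{(n+1)}}$ consisting of the sequences of functions which do not depend on the last coordinate. Our affine sort and our group are
$$X=f+K,\qquad G=\{g\in\Sym(M):gf\in X\}.$$
This is a variant of the passage from a graph to its switching class. Equivalently, $G$ is the automorphism group of the structure $(M,(R_n)_n)$, where $R_n(\bar a,b,b')$ says that $f_n(\bar a,b)=f_n(\bar a,b')$.

\begin{lemma}\label{lem:homog}
Let $A\subseteq M$ be finite and let $e\colon A\to M$ be injective. Suppose that, for each $n$, the function $f_n\circ e-f_n$ on $A^{(n+1)}$ does not depend on the last coordinate. Then $e$ extends to an element of $G$.
\end{lemma}

\begin{proof}
The hypothesis passes from $e$ to $e^{-1}$. By back-and-forth, it suffices to add a given $b\notin A$ to the domain of $e$. Choose $c\in K$ with $f\circ e=f+c$ on $A$. The extension property of $(M,f)$ gives an injective extension $e'$ of $e$ to $A\cup\{b\}$ with $f\circ e'=f+c$ on $A\cup\{b\}$.
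\end{proof}

\begin{theorem}\label{thm:oligo}
The oligomorphic group $G$ has \textup{(E)}. It is not precompact, it has no nontrivial compact normal subgroup, and $M(G)$ is metrizable.
\end{theorem}

\begin{proof}
We first show that $X$ is minimal. Let $Y\subseteq X$ be a subflow. It contains an $H$-fixed point $f+c$. Then $c$ is $H$-invariant, so $c_n(\bar a)$ depends only on the type of the $n$-tuple $\bar a$ in $(M,<,f)$. This type is determined by the restrictions of $<,f_1,\dots,f_{n-1}$ to $\bar a$.

Fix $x\in X$ and a finite $A\subseteq M$. Define functions $f_n'$ on $A^{(n+1)}$ by recursion on $n$:
$$f'_n(\bar a,b)=x_n(\bar a,b)-c_n\big(\text{the type of $\bar a$ in }(A,<,f'_1,\dots,f'_{n-1})\big).$$
Let $e$ embed $(A,<,f')$ into $(M,<,f)$. Then $(f+c)\circ e=x$ on $A$. Since $x-f\in K$, Lemma \ref{lem:homog} extends $e$ to some $g\in G$. The point $g^{-1}(f+c)\in Y$ agrees with $x$ on $A$. So $Y$ is dense, and $Y=X$.

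The map $(x,y)\mapsto y-x$ from $X\times X$ onto $K$ shows that $K$ is visible. By Lemma \ref{lem:shift}, bounded $G_{\bar a}$-invariant functions are visible for every nonempty finite tuple $\bar a$. These functions are dense in $\RUC(G)$, so $G$ has (E).

For distinct $a,b\in M$, the orbit $H_ab$ is infinite, and hence so is $G_ab$. In particular, $G$ is not precompact. If $N$ is a compact normal subgroup, then $Na$ is finite and $G_a$-invariant. So $Na=\{a\}$ for all $a$, and $N$ is trivial. Finally, $H$ is a closed, coprecompact, extremely amenable subgroup of $G$, which implies that $M(G)$ is metrizable \cite{MNT}.
\end{proof}

\begin{remark}
Let $\bar m$ enumerate $M$, and let $\mathfrak C$ be a monster model extending $(M,(R_n)_n)$. By genericity and compactness, every subset of $M^{(n)}$ is defined by $R_n(\bar x,b,b')$ for some $b,b'\in\mathfrak C$. Hence $g\mapsto\tp(g^{-1}\bar m/\mathfrak C)$ extends to a homeomorphism from $S(G)$ onto the convolution semigroup $S^{\mathrm{sfs}}_{\bar m}(\mathfrak C,M)$ of \cite{GHK}. So, for this structure, the convolution semigroup of types acts faithfully on the minimal flow $X$.
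\end{remark}

\section{On classification of locally compact groups I: separated coverings}\label{sec:scp}
In the examples above, a minimal flow can encode arbitrary data placed at distant points of the group. We now show that, for locally compact groups, this is the only source of (E). In this section, $G$ is \textbf{locally compact and noncompact}.

\begin{definition}\label{def:scp}
\begin{enumerate}
\item $G$ has the \emph{separated covering property} (SCP) if, for every minimal flow $X$, nonempty open $W\subseteq X$ and compact $D\subseteq G$, there is a finite $D$-separated set $S$ with $X=\bigcup_{s\in S}s^{-1}W$.
\item A finite family $(A_i)_{i\in I}$ of closed subsets of a flow $X$ is \emph{$D$-free} if, for every finite $D$-separated set $S$ and every $\alpha\colon S\to I$, there is $x\in X$ with $sx\in A_{\alpha(s)}$ for all $s\in S$. The family is \emph{free} if it is $D$-free for some compact $D$.
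\end{enumerate}
\end{definition}

Freeness is a strong form of combinatorial independence in the sense of Kerr and Li \cite{KL}. By compactness of $X$, the condition in (2) extends to infinite $S$.

\begin{theorem}\label{thm:dichotomy}
The following are equivalent:
\begin{enumerate}
\item $G$ has \textup{(E)};
\item some finite power of $M(G)$ contains a free pair of disjoint closed sets;
\item $G$ fails \textup{SCP};
\item some minimal flow contains a free pair of disjoint closed sets.
\end{enumerate}
\end{theorem}

The next four lemmas prove the theorem.

\begin{lemma}
$(1)\Rightarrow(2)$.
\end{lemma}

\begin{proof}
Let $V$ be a compact symmetric identity neighborhood, and let $\Lambda$ be a maximal $V$-separated set. Then $\kappa=|\Lambda|$ is infinite. Compact sets meet $\Lambda$ in finite sets, so $G$ is not a union of fewer than $\kappa$ compact sets.

List as $(F_0^\xi,F_1^\xi)_{\xi<\kappa}$ all pairs of finite subsets of $\Lambda$ with $V^3F_0^\xi\cap F_1^\xi=\emptyset$, and put $F^\xi=F_0^\xi\cup F_1^\xi$. Choose $g_\xi\in G$ recursively so that
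$$V^3F^\xi g_\xi\cap F^\eta g_\eta=\emptyset\qquad\text{for all }\eta<\xi.$$
This is possible because each $\eta$ excludes only a compact set of choices. Put $A_i=\bigcup_\xi VF_i^\xi g_\xi$ for $i=0,1$. Then $VA_0\cap A_1=\emptyset$, so $A_0$ and $A_1$ have disjoint closures in $S(G)$.

By (E), the compact sets $\Theta(\cl A_0)$ and $\Theta(\cl A_1)$ are disjoint in $M(G)^{M(G)}$. By compactness, their projections to some finite set of coordinates $\bar x=(x_1,\dots,x_n)$ are disjoint. Call these projections $C_0,C_1\subseteq M(G)^n$. Thus $A_i\bar x\subseteq C_i$.

We check that $(C_0,C_1)$ is $V^5$-free. Let $S$ be finite and $V^5$-separated, and let $\alpha\colon S\to\{0,1\}$. For $s\in S$, choose $\lambda_s\in\Lambda$ with $s\in V\lambda_s$. The sets $F_i=\{\lambda_s:\alpha(s)=i\}$ satisfy $V^3F_0\cap F_1=\emptyset$, so they form the pair with some index $\xi$. Then $sg_\xi\in A_{\alpha(s)}$ for all $s\in S$, and the point $g_\xi\bar x$ is as required.
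\end{proof}

\begin{lemma}\label{lem:induction}
$(2)\Rightarrow(3)$.
\end{lemma}

\begin{proof}
Write $X=M(G)$, and suppose that $G$ has SCP. Let $C_0,C_1\subseteq X^n$ be disjoint and closed, and let $D\ni1$ be compact. We show that the pair is not $D$-free.

A \emph{pattern} is a map $\alpha\colon F\to\{0,1\}$, where $F$ is finite and $D$-separated. A point $z\in X^n$ \emph{realizes} $\alpha$ if $\gamma z\in C_{\alpha(\gamma)}$ for all $\gamma\in F$. This is a closed condition on $z$. For $0\le j\le n$, call $y\in X^j$ \emph{full} if every pattern is realized in $\{y\}\times X^{n-j}$. No point of $X^n$ is full, since no point realizes both patterns with domain $\{1\}$. We need to show that the empty tuple is not full, so it suffices to prove the following.

\medskip
\noindent\emph{Claim.} If no point of $X^{j+1}$ is full, then no point of $X^j$ is full.
\medskip

Fix $x_*\in X$. For each $y\in X^j$, some pattern is not realized in $\{(y,x_*)\}\times X^{n-j-1}$. By compactness, the same pattern works on a neighborhood of $(y,x_*)$. Using compactness again, we obtain an open cover $O_1,\dots,O_r$ of $X^j$, an open set $W\ni x_*$, and patterns $\alpha_l\colon F_l\to\{0,1\}$ such that
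\begin{equation}\tag{$*$}
\alpha_l\text{ is not realized in }O_l\times W\times X^{n-j-1}\qquad(1\le l\le r).
\end{equation}
Put $E=\bigcup_lF_l$. By SCP, there is a finite $E^{-1}DE$-separated set $S$ with $X=\bigcup_{s\in S}s^{-1}W$.

Now let $y\in X^j$. For each $s\in S$, choose $l(s)$ with $sy\in O_{l(s)}$. By Lemma \ref{lem:sep}(3), the formula $\alpha(\gamma s)=\alpha_{l(s)}(\gamma)$ defines a pattern on $\bigcup_sF_{l(s)}s$. Suppose that $(y,x,w)\in X^j\times X\times X^{n-j-1}$ realizes $\alpha$. Choose $s\in S$ with $sx\in W$. Then $(sy,sx,sw)$ realizes $\alpha_{l(s)}$, contradicting $(*)$. So $y$ is not full.
\end{proof}

\begin{lemma}
$(3)\Rightarrow(4)$.
\end{lemma}

\begin{proof}
Let $X,W,D$ witness the failure of SCP, with $1\in D$. By minimality, there is a finite $T\subseteq G$ with $X=\bigcup_{t\in T}t^{-1}W$. The closed sets $X\setminus t^{-1}W$, for $t\in T$, have empty intersection. They form a $T^{-1}DT$-free family. Indeed, if $S$ is finite and $T^{-1}DT$-separated and $\alpha\colon S\to T$, then $\{\alpha(s)s:s\in S\}$ is $D$-separated by Lemma \ref{lem:sep}(3). So some $x$ satisfies $\alpha(s)sx\notin W$ for all $s\in S$.

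Let $(A_1,\dots,A_k)$ be a free family in $X$ with empty intersection and with $k$ least possible. Say it is $D_1$-free, where $1\in D_1$. Each $A_i$ is nonempty, so $k\ge2$. Suppose that $k\ge3$, and put $A_*=A_1\cap A_2$. By the choice of $k$, the family $(A_*,A_3,\dots,A_k)$ is not $D_1$-free. So there are a finite $D_1$-separated set $E$ and a map $\beta\colon E\to\{*,3,\dots,k\}$ such that no $x$ satisfies $\gamma x\in A_{\beta(\gamma)}$ for all $\gamma\in E$.

For $i=1,2$, obtain $\beta_i$ from $\beta$ by replacing the value $*$ with $i$, and put
$$C_i=\{x\in X:\gamma x\in A_{\beta_i(\gamma)}\text{ for all }\gamma\in E\}.$$
These sets are closed, and they are disjoint by the choice of $\beta$. Let $S$ be finite and $E^{-1}D_1E$-separated, and let $\alpha\colon S\to\{1,2\}$. By Lemma \ref{lem:sep}(3), the set $ES$ is $D_1$-separated and the map $\gamma s\mapsto\beta_{\alpha(s)}(\gamma)$ is well defined on it. Applying $D_1$-freeness to this map gives $x$ with $sx\in C_{\alpha(s)}$ for all $s\in S$. Thus $(C_1,C_2)$ is free, contradicting the choice of $k$. So $k=2$.
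\end{proof}

\begin{lemma}
$(4)\Rightarrow(1)$.
\end{lemma}

\begin{proof}
Let $(C_0,C_1)$ be a disjoint $D$-free pair in a minimal flow $X$, where $D$ is a compact symmetric identity neighborhood.

Every $p\in S(G)$ lies in the closure of a $D$-separated subset $\Lambda_p$ of $G$. To see this, let $\Lambda$ be a maximal $D$-separated set. The set $D\cdot\cl\Lambda$ is compact and contains $G$, so $p\in\cl(d\Lambda)$ for some $d\in D$. The set $d\Lambda$ is $dDd^{-1}$-separated. By Lemma \ref{lem:sep}(2), it is a finite union of $D$-separated sets, and $p$ lies in the closure of one of them.

Now let $p\sim q$, and suppose that $q\notin Dp$. Since $D$ is compact, there are open sets $O_p\ni p$ and $O_q\ni q$ with $DO_p\cap O_q=\emptyset$. The sets $A=\Lambda_p\cap O_p$ and $B=\Lambda_q\cap O_q$ are disjoint, and their union is $D$-separated. So some $x\in X$ satisfies $Ax\subseteq C_0$ and $Bx\subseteq C_1$. Then $px\in C_0$ and $qx\in C_1$, which contradicts the visibility of $X$.

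Hence $q=dp$ for some $d\in D$. For $y\in M(G)$ we get $py=qy=d(py)$. By Fact \ref{fact:veech}, $d=1$, and so $p=q$.
\end{proof}

\section{On classification of locally compact groups II: entropy and the Lie case}\label{sec:lie}
We now give a condition on the group itself which implies SCP, and show that it is also necessary for Lie groups. Let $G$ be a noncompact locally compact group with a right Haar measure $m$.

\subsection{Conjugation entropy}
For a relatively compact open identity neighborhood $V$ and a nonempty finite $F\subseteq G$, put
$$V_F=\bigcap_{\gamma\in F}\gamma^{-1}V\gamma,\qquad c(F,V)=\max_{\gamma\in F}\frac{m(V)}{m(\gamma V_F\gamma^{-1})}.$$
The next definition is modelled on Bowen's volume formula for entropy \cite{Bo} and on naive entropy \cite{Bu}.

\begin{definition}\label{def:entropy}
$G$ has \emph{zero conjugation entropy} if, for every $V$ as above, every compact $C\subseteq G$ and every $\epsilon>0$, there are arbitrarily large finite $C$-separated sets $F$ with $\log c(F,V)\le\epsilon|F|$.
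\end{definition}

\begin{remark}\label{rem:entropy}
\begin{enumerate}
\item If $\emptyset\neq F'\subseteq F$, then $c(F',V)\le c(F,V)$. If $V_1\subseteq V$, then $c(F,V)\le\frac{m(V)}{m(V_1)}c(F,V_1)$.
\item By (1) and Lemma \ref{lem:sep}(2), it is enough to check the definition when $C$ is one fixed compact identity neighborhood.
\item If $G$ has a basis of conjugation-invariant identity neighborhoods, then it has zero conjugation entropy. This applies to abelian groups and to discrete groups.
\end{enumerate}
\end{remark}

\begin{theorem}\label{thm:entropy}
If $G$ has zero conjugation entropy, then it has \textup{SCP}. In particular, it does not have \textup{(E)}.
\end{theorem}

\begin{proof}
Let $X$ be minimal, let $W\subseteq X$ be nonempty and open, and let $D_0\ni1$ be compact and symmetric. By minimality and compactness, we can find an open cover $W_1,\dots,W_r$ of $X$, elements $t_1,\dots,t_r\in G$, and a relatively compact symmetric open identity neighborhood $V$ such that
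$$V^3W_i\subseteq t_i^{-1}W\qquad(1\le i\le r).$$
Put $D=\bigcup_it_i^{-1}D_0t_i$. It suffices to find an index $i$ and a $D$-separated set $S$ such that $Sx$ meets $t_i^{-1}W$ for every $x\in X$. Indeed, $t_iS$ is then $D_0$-separated, and by compactness a finite subset of it witnesses SCP.

\medskip
\noindent\emph{Step 1: a random separated set.}
Let $\Lambda$ be a maximal $V$-separated set. For $g\in G$, choose $\lambda(g)\in\Lambda\cap Vg$. By Lemma \ref{lem:sep}(1), there is $b$ with $|\Lambda\cap Dg|\le b$ for all $g$. Attach independent fair bits to the points of $\Lambda$. Let $S$ be the set of those $\lambda\in\Lambda$ which are the only point of $\Lambda\cap D\lambda$ with bit $1$. Then $S$ is always $D$-separated. The event $\lambda\in S$ is determined by the bits in $D\lambda$, and it has probability at least $\delta:=2^{-b}$.

\medskip
\noindent\emph{Step 2: a set of return times.}
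Let $C$ be the closure of $VD^2V$, and put $a=m(VC)/m(V)$. Fix $x_0\in X$. Take a large $C$-separated set $F_0$ with $\log c(F_0,V)\le\delta|F_0|/(2r)$. For some $i$, the set $F=\{\gamma\in F_0:\gamma x_0\in W_i\}$ has at least $|F_0|/r$ elements. So $c(F,V)\le e^{\delta|F|/2}$. By taking $F_0$ large enough, we ensure that
\begin{equation}\tag{$\dagger$}
e\cdot e^{-\delta|F|}\cdot a|F|^2c(F,V)\le1.
\end{equation}

\medskip
\noindent\emph{Step 3: the local lemma.}
Let $H$ be a maximal $(V_F)^2$-separated set. Then $G=(V_F)^2H$, and the sets $V_Fh$, for $h\in H$, are pairwise disjoint. For $h\in H$, let $B_h$ be the event that $\lambda(\gamma h)\notin S$ for all $\gamma\in F$. It is determined by the bits in $\bigcup_{\gamma\in F}DV\gamma h$. Since $F$ is $C$-separated, the sets $DV\gamma h$ are pairwise disjoint for fixed $h$. Hence
$$\mathbb{P}(B_h)\le(1-\delta)^{|F|}\le e^{-\delta|F|}.$$

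If $B_h$ and $B_{h'}$ share a bit, then $\gamma'h'\in C\gamma h$ for some $\gamma,\gamma'\in F$. Fix $h,\gamma,\gamma'$, and let $h'$ range over the points of $H$ with this property. The sets $\gamma'V_Fh'$ are pairwise disjoint, and
$$\gamma'V_Fh'\subseteq V\gamma'h'\subseteq VC\gamma h.$$
By right invariance, each of them has measure $m(\gamma'V_F\gamma'^{-1})$, and $m(VC\gamma h)=m(VC)$. So there are at most $a\,c(F,V)$ such points $h'$. Thus $B_h$ shares a bit with at most $a|F|^2c(F,V)$ events. By $(\dagger)$ and Fact \ref{fact:LLL}, we can fix the bits so that no $B_h$ occurs.

\medskip
\noindent\emph{Step 4: covering.}
Let $x\in X$. The open set $\bigcap_{\gamma\in F}\gamma^{-1}W_i$ contains $x_0$. By minimality, there is $g\in G$ with $Fgx\subseteq W_i$. Choose $h\in H\cap(V_F)^2g$. Since $B_h$ does not occur, $s:=\lambda(\gamma h)$ belongs to $S$ for some $\gamma\in F$. We have $\gamma h\in V^2\gamma g$, so $s\in V^3\gamma g$. Therefore $sx\in V^3W_i\subseteq t_i^{-1}W$.

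This proves SCP. The last assertion follows from Theorem \ref{thm:dichotomy}.
\end{proof}

\subsection{Groups with noncompact identity component}
For a Lie group $G$, fix a norm on its Lie algebra $\mathfrak g$. For finite $F\subseteq G$, put
$$L(F)=\max\big(\{1\}\cup\{\|\Ad(\gamma'\gamma^{-1})\|:\gamma,\gamma'\in F\}\big).$$

\begin{lemma}\label{lem:Ad}
Let $G$ be a Lie group and let $U$ be a compact identity neighborhood. Suppose that there are finite $U$-separated sets $F_j$ with $|F_j|\to\infty$ and $\log L(F_j)/|F_j|\to0$. Then $G$ has zero conjugation entropy.
\end{lemma}

\begin{proof}
Write $\mathfrak g(\rho)$ for the open ball of radius $\rho$ in $\mathfrak g$. Given $V$, choose $\rho>0$ so small that $\exp\mathfrak g(\rho)\subseteq V$ and $\exp$ is a diffeomorphism on $\mathfrak g(2\rho)$. For $\gamma\in F$,
$$\gamma V_F\gamma^{-1}=\bigcap_{\gamma'\in F}(\gamma'\gamma^{-1})^{-1}V(\gamma'\gamma^{-1})\supseteq\exp\mathfrak g\big(\rho/L(F)\big).$$
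Hence $c(F,V)\le a_VL(F)^{\dim G}$, with $a_V$ independent of $F$. Now use Remark \ref{rem:entropy}(2).
\end{proof}

\begin{cor}\label{cor:connected}
A locally compact group $G$ whose identity component $G^0$ is noncompact has zero conjugation entropy, and so does not have \textup{(E)}. In particular, Conjecture \ref{conj:pestov} holds for connected locally compact groups.
\end{cor}

\begin{proof}
Assume first that $G$ is a Lie group. We claim that there is $Y\in\mathfrak g$ such that $\exp(\R Y)$ is not relatively compact and all eigenvalues of $\ad Y$ have real part $0$.

If the eigenvalue condition holds for all elements of $\mathfrak g$, the claim follows from Fact \ref{fact:groups}(2). Otherwise, some $\ad Z$ has an eigenvalue with positive real part. Take a nonzero $Y\in\mathfrak g$ in the sum of the generalized eigenspaces of $\ad Z$ for such eigenvalues. Bracketing with $Y$ strictly increases the real parts of the eigenvalues, so $\ad Y$ is nilpotent. It is nonzero, because $[Z,Y]\ne0$. Thus $\Ad(\exp tY)$ is unbounded in $t$, and the claim follows.

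By Fact \ref{fact:groups}(2), the map $t\mapsto\exp tY$ is proper. Fix a compact identity neighborhood $U$. For sufficiently large $\tau$, all the sets $F_j=\{\exp(i\tau Y):0\le i<j\}$ are $U$-separated. Since $L(F_j)$ grows at most polynomially in $j$, Lemma \ref{lem:Ad} applies.

In the general case, fix $V$ and $C$ as in Definition \ref{def:entropy}. By Fact \ref{fact:groups}(1) and Remark \ref{rem:entropy}(1), we may shrink $V$ so that $V=\pi^{-1}(\bar V)$. Here $\pi\colon G_1\to G_1/N$ is the quotient map from an open subgroup onto a Lie group, and $N$ is compact. Since $G^0\subseteq G_1$ and $\pi$ is proper, the identity component of $G_1/N$ is noncompact. Let $\bar F\subseteq G_1/N$ be a finite $\pi(C\cap G_1)$-separated set, and lift it bijectively to $F\subseteq G_1$. Then $F$ is $C$-separated and $V_F=\pi^{-1}(\bar V_{\bar F})$, so $c(F,V)=c(\bar F,\bar V)$. The conclusion follows from the Lie case.
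\end{proof}

\subsection{The Ellis problem for Lie groups}
We need the usual interpolation property of lacunary sequences.

\begin{lemma}\label{lem:lacunary}
Let $B\in\GL_d(\Z)$ have an eigenvalue off the unit circle. There are a character $\chi\colon\mathbb T^d\to\R/\Z$ and an integer $l\ge1$ with the following property. Whenever $j_1<\dots<j_r$ are integers with gaps at least $l$ and $a_1,\dots,a_r\in\R/\Z$, there is $t\in\mathbb T^d$ with
$$\chi(B^{j_i}t)\in a_i+[-1/8,1/8]\qquad(1\le i\le r).$$
\end{lemma}

\begin{proof}
Since $\det B=\pm1$, there is $v\in\C^d\setminus\{0\}$ with $Bv=\mu v$ and $|\mu|>1$. Rescale $v$ so that one of its coordinates is $1$, and let $\chi$ be that coordinate on $\mathbb T^d=\R^d/\Z^d$. For $w\in\C$, the point $t=\operatorname{Re}(wv)+\Z^d$ satisfies $\chi(B^jt)=\operatorname{Re}(\mu^jw)+\Z$ for all $j\in\Z$.

Choose $l$ with $|\mu|^l\ge8$. We construct closed discs $\Delta_i\subseteq\C$ of radius $1/8$ such that the center of $\Delta_i$ has real part in the class $a_i$, and $\Delta_{i+1}\subseteq\mu^{j_{i+1}-j_i}\Delta_i$. This is possible because the disc on the right has radius at least $1$, and we need to move its center by at most $1/2$. Any $w\in\mu^{-j_r}\Delta_r$ gives the required point.
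\end{proof}

\begin{theorem}\label{thm:lie}
For a noncompact Lie group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ has \textup{(E)};
\item $G$ does not have zero conjugation entropy;
\item $G^0$ is compact, $G/G^0$ is virtually infinite cyclic, and $\Ad(g)$ has an eigenvalue off the unit circle for some $g\in G$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$ is Theorem \ref{thm:entropy}.

By Corollary \ref{cor:connected}, each of (2) and (3) implies that $K:=G^0$ is compact, so assume this. Then $\Gamma=G/K$ is infinite and discrete. A set is $K$-separated exactly when it maps injectively to $\Gamma$. Let $T\cong\mathbb T^d$ be the identity component of the center of $K$, where possibly $d=0$. Conjugation on $T$ gives a homomorphism $\rho\colon\Gamma\to\GL_d(\Z)$.

There is an $\Ad(G)$-invariant decomposition $\mathfrak g=\mathfrak t\oplus\mathfrak s$, where $\mathfrak t$ is the Lie algebra of $T$ and $\mathfrak s=[\mathfrak g,\mathfrak g]$. On $\mathfrak t$, the operator $\Ad(g)$ is $\rho(gK)$. On $\mathfrak s$, it preserves the Killing form, which is definite. So we may choose the norm so that $\|\Ad(g)\|\le\max(1,\|\rho(gK)\|)$. Moreover, every eigenvalue of $\Ad(g)$ off the unit circle is an eigenvalue of $\rho(gK)$.

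\medskip
$(2)\Rightarrow(3)$. We use Lemma \ref{lem:Ad} three times, with $U=K$.

First, $\ker\rho$ is finite. Otherwise, lifts of its finite subsets would be arbitrarily large $K$-separated sets $F$ with $L(F)=1$.

Second, every finitely generated subgroup of $\rho(\Gamma)$ is virtually cyclic. Otherwise, lift the ball of radius $j$ in a counterexample to a $K$-separated set $F_j$ of the same size. Then $\log L(F_j)=O(j)$, while $|F_j|/j$ is unbounded by Fact \ref{fact:groups}(3). Lemma \ref{lem:Ad} would apply to a subsequence.

By Fact \ref{fact:groups}(4), $\rho(\Gamma)$ has a torsion-free subgroup of finite index. A torsion-free virtually cyclic group is cyclic, so this subgroup is locally cyclic, and hence abelian. By Fact \ref{fact:groups}(4) again, it is finitely generated, and hence cyclic. As $\Gamma$ is infinite and $\ker\rho$ is finite, $\Gamma$ is virtually infinite cyclic.

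Third, take $g\in G$ whose image in $\Gamma$ has infinite order, and put $F_j=\{g^i:0\le i<j\}$. If all eigenvalues of $\Ad(g)$ were on the unit circle, then $L(F_j)$ would grow at most polynomially. This is again impossible, so (3) holds.

\medskip
$(3)\Rightarrow(1)$. By Theorem \ref{thm:dichotomy}, it is enough to show that SCP fails. Take $g$ as in (3), put $B=\rho(gK)$, and take $\chi$ and $l$ from Lemma \ref{lem:lacunary}. The image of $g$ in $\Gamma$ has infinite order. So $\langle g\rangle$ is discrete, it meets $K$ trivially, and $K\langle g\rangle$ has finite index in $G$.

Our affine sort is the compact homogeneous space $X=G/\langle g\rangle$, with base point $x_0$. It is a minimal flow, and $k\mapsto kx_0$ is a homeomorphism from $K$ onto an open subset of $X$. Choose a nonempty open $V\subseteq K$ with
$$\chi(V^{-1}V\cap T)\subseteq(-1/4,1/4)+\Z.$$
Put $W=Vx_0$ and $D=\bigcup_{|j|<l}Kg^j$. Let $S$ be a finite $D$-separated set. We will find $t\in T$ such that $stx_0\notin W$ for all $s\in S$.

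If $s\notin K\langle g\rangle$, then $stx_0\notin Kx_0$ for every $t\in T$. Each remaining element of $S$ has the form $s=k_sg^{j_s}$ with $k_s\in K$, and the exponents $j_s$ differ pairwise by at least $l$. For such $s$,
$$stx_0\in W\iff k_s\cdot B^{j_s}t\in V.$$
If $t$ and $t'$ both satisfy this condition, then $(B^{j_s}t)^{-1}(B^{j_s}t')\in V^{-1}V\cap T$. So there is $a_s\in\R/\Z$ such that
$$stx_0\in W\ \Longrightarrow\ \chi(B^{j_s}t)\in a_s+(-1/4,1/4).$$
Lemma \ref{lem:lacunary} gives $t\in T$ with $\chi(B^{j_s}t)\in a_s+1/2+[-1/8,1/8]$ for all these $s$. Then $tx_0\notin\bigcup_{s\in S}s^{-1}W$, as required.
\end{proof}

\begin{example}\label{ex:torus}
For $B\in\GL_d(\Z)$, the group $\mathbb T^d\rtimes_B\Z$ has (E) if and only if $B$ has an eigenvalue off the unit circle. Its closed cocompact subgroup $\Z$ does not have (E). Neither does $(\mathbb T^d\rtimes_B\Z)\times\Z$.
\end{example}

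Theorem \ref{thm:dichotomy} covers all noncompact locally compact groups, but we have converted it into an entropy criterion only for Lie groups. Also, all our counterexamples are disconnected. This leaves two questions.

\begin{question}
Does SCP imply zero conjugation entropy for every noncompact locally compact group?
\end{question}

\begin{question}
Is there a connected noncompact Polish group with (E)? By Corollary \ref{cor:connected}, it cannot be locally compact.
\end{question}

\end{document}
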